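\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\title{Maximal degenerations of Calabi--Yau manifolds and\\ a criterion for torus quotients by counting components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Take a maximal degeneration of $n$-dimensional projective manifolds with trivial canonical bundle. After a base change of order $m$, the number of components of a minimal model is a polynomial in $m$ of degree $n$. We prove that its coefficient of $m^{n-2}$ is non-negative, and that it vanishes only if the manifolds are \'etale quotients of abelian varieties. This is a mirror counterpart of the theorems of Miyaoka and Yau on the second Chern class. We also prove that a log smooth Calabi--Yau pair with maximal boundary is toric as soon as its two-dimensional strata are toric.
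\end{abstract}

\section*{Introduction}

Our aim is to extend to every dimension a feature of the cusps of the moduli spaces of $K3$ surfaces.

Nagano \cite{N} inverts the period mapping of a family of $K3$ surfaces and obtains the modular forms for the lattice $U\oplus U\oplus A_2(-1)$. A curve which tends to the zero-dimensional cusp has a monodromy vector $v\in U\oplus A_2(-1)$. By Friedman--Scattone \cite{FS}, the central fibre of a Kulikov model over this curve has $\frac12(v,v)+2$ components. For principally polarized abelian varieties, the corresponding number is $\det v$. So, the constant term $2$ distinguishes $K3$ surfaces from abelian surfaces. We shall identify the term which plays this role in higher dimension.

Let $B$ be a smooth complex algebraic curve with a local coordinate $t$ at a point $0$. We shrink $B$ freely. Let $\X\to B$ be a flat projective morphism whose fibres $X_t$ $(t\neq0)$ are connected manifolds of dimension $n\geq2$ with trivial canonical bundle.

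\begin{df}
We call $\X$ a minimal model if $\X$ is normal and $\Q$-factorial, $X_0$ is reduced, $(\X,X_0)$ is dlt and $K_\X\sim0$. We say that the degeneration is maximal if some $n+1$ components of $X_0$ have a common point.
\end{df}

Every degeneration acquires a minimal model after a finite base change. It is maximal exactly when the monodromy on $H^n(X_t)$ has a Jordan block of size $n+1$ (see \cite{NXY} Sections 1 and 2). We stress that $\X$ may be singular.

For a minimal model of a maximal degeneration, let $\tau(m)$ be the number of $\frac1m$-integral points of the dual complex of $X_0$. It is the number of components in any minimal model of the base change $t=u^m$, and it depends only on the family over $B-\{0\}$ (Proposition \ref{PropTau}).

\begin{thm}\label{ThmMain} (see Theorem \ref{ThmIneq} and Theorem \ref{ThmEq})

(1) There are integers $s_0>0$ and $Q\geq0$ such that
$$
\tau(m)=\frac{s_0}{n!}\,m^n+\frac{Q}{12\,(n-2)!}\,m^{n-2}+(\text{terms of lower degree}).
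$$

(2) If $Q=0$, then $X_t$ is an \'etale quotient of an abelian variety. In particular, $Q>0$ whenever $X_t$ is simply connected.
\end{thm}

Part (1) is a short computation. The main work lies in (2). Its proof also gives the following theorem.

\begin{thm}\label{ThmToric} (see Section 3.3)
Let $Z$ be a projective manifold of dimension at least $2$. Let $\partial Z\in|-K_Z|$ be a simple normal crossing divisor with a zero-dimensional stratum. Then, $(Z,\partial Z)$ is a toric pair if and only if each two-dimensional stratum, with its induced boundary, is a toric pair.
\end{thm}

Let us explain the background. The dual complex is the essential skeleton of Kontsevich--Soibelman \cite{KS}. In the program of Gross--Siebert \cite{GS}, its integral points index theta functions on a polarized mirror $(Y,H)$. Hence $\tau$ should be the Hilbert polynomial of $(Y,H)$. Under this heuristic, Theorem \ref{ThmMain} corresponds to the inequality of Miyaoka \cite{Mi} and the theorem of Yau \cite{Y} (Table 1). No mirror is used in our proofs.

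\begin{table}[h]
\centering
\begin{tabular}{ccc}
\toprule
 & Polarized manifold $(Y,H)$ & Maximal degeneration\\
\midrule
Polynomial & $\chi(Y,mH)$ & $\tau(m)$\\
Leading term & $H^n$ & $s_0$\\
Next term & $c_2(Y)H^{n-2}\geq0$ & $Q\geq0$\\
If it vanishes & $Y$ is a torus quotient & $X_t$ is a torus quotient\\
\bottomrule
\end{tabular}
\caption{The classical statements and Theorem \ref{ThmMain}}
\end{table}

The number $Q$ is a sum of charges of anticanonical surfaces in the sense of Friedman--Miranda \cite{FM}. For $n=2$, the theorem is classical, with $Q=24$ for $K3$ surfaces (see \cite{E}). In higher dimension, Nicaise--Xu--Yu \cite{NXY} proved that $X_0$ has normal crossings along its one-dimensional strata, and Mazzon--Pille-Schneider \cite{MP} studied models along strata that are assumed to be toric. Goto--Odaka \cite{GO} went in the direction opposite to ours: they started from quotients of abelian varieties and described their skeleta. Our main tools are the Fano models of Koll\'ar--Xu \cite{KX} and the toric criterion of Brown--McKernan--Svaldi--Zong \cite{BMSZ}. The idea of controlling coverings of a boundary by a Lefschetz theorem on a Fano model is due to \cite{KX}.

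In Section 1, we compute $\tau$ and prove the inequality. Section 2 collects properties of the orbifolds which occur when $Q=0$. In Section 3, we show that a pair with toric boundary is a quotient of a toric pair. In Section 4, we apply this to all strata of $X_0$.

In Section 5, we return to inverse period mappings. It is natural to ask which tube domains arise from Calabi--Yau manifolds as the domain of \cite{N} arises from $K3$ surfaces (Gross \cite{Gr}, Friedman--Laza \cite{FL}). We show that, apart from torus quotients, only domains of rank at most $2$ can occur, provided that the number of components is a polynomial in the monodromy vector. We have not been able to remove this hypothesis, so the general question is not settled here. Theorems \ref{ThmMain} and \ref{ThmToric} do not depend on it.

\section{Minimal models and the polynomial $\tau$}

Throughout this section, $\X$ is a minimal model of a maximal degeneration.

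\subsection{Strata}

By a Calabi--Yau pair we mean a dlt pair $(Y,\partial Y)$ with $\partial Y$ reduced and $K_Y+\partial Y\sim0$, where either $Y$ is projective or $(Y,\partial Y)=(\X,X_0)$. Its volume form is a rational top form $\Omega$ with divisor $-\partial Y$. The log discrepancy of a prime divisor $P$ over $Y$ is $1+{\rm ord}_P\,\Omega$. The strata are $Y$ and the components of the intersections of components of $\partial Y$. We write snc for simple normal crossing.

We use the following facts (\cite{K} Theorems 4.16, 4.19 and 4.40, \cite{KM} Theorem 5.22).
\begin{itemize}
\item[(i)] $Y$ has rational singularities, so it is Cohen--Macaulay. The strata in $\partial Y$ are the lc centres. They are normal, and the pair is snc at their generic points. An intersection of strata is a union of strata.
\item[(ii)] Let $Z$ be a stratum and $\partial Z$ be the union of the smaller strata in $Z$. Then $(Z,\partial Z)$ is a Calabi--Yau pair, whose volume form is the residue of $\Omega$. Here, the different has no fractional part, since $K_Y+\partial Y$ is Cartier.
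\item[(iii)] All minimal strata have the same dimension.
\end{itemize}
Fact (i) holds for every dlt pair with reduced boundary.

Let $s_j$ be the number of $j$-dimensional strata of $X_0$. By (ii) and (iii), a one-dimensional stratum is a copy of $\mathbb{P}^1$ containing exactly two point strata. A point stratum lies on $n+1$ such curves. Hence,
\begin{align}\label{s01}
2s_1=(n+1)s_0 .
\end{align}
A $j$-dimensional stratum gives an $(n-j)$-simplex of the dual complex. Counting the interior points of each simplex, we have
\begin{align}\label{tau}
\tau(m)=\sum_{j=0}^n s_j\binom{m-1}{n-j}.
\end{align}

\begin{prop}\label{PropTau}
The number $\tau(m)$ depends only on the family over $B-\{0\}$. The central fibre of any minimal model of the base change $t=u^m$ has $\tau(m)$ components.
\end{prop}

\begin{proof}
Call a divisorial valuation over $t=0$ essential if $\Omega$ has a pole along it. The generic fibre determines $\Omega$ up to a function on $B$. The order of this function at $0$ is fixed by the condition that poles exist and all of them are simple. So, the essential valuations do not depend on the model. On a minimal model, they are the monomial valuations at the generic points of the strata. Those with ${\rm ord}\,t=1$ are exactly the components of the central fibre.

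Under a finite cover, log discrepancies are multiplied by ramification indices. So, the essential valuations of the base change are those lying over essential valuations. At the generic point of a $j$-dimensional stratum, the base change is given by $z_0\cdots z_{n-j}=u^m$. The essential valuations centred there with ${\rm ord}\,u=1$ correspond to positive integral weights of $z_0,\dots,z_{n-j}$ with sum $m$. Their number is $\binom{m-1}{n-j}$.
\end{proof}

\subsection{Local coverings}

Let $x\in X_0$. Let $D_0,\dots,D_r$ be the components through $x$, and $Z$ be the smallest stratum containing $x$. On the \'etale germ of $\X$ at $x$, write $ND_i={\rm div}(f_i)$ for some $N>0$. Adjoin the roots $z_i=f_i^{1/N}$ to the function field of the germ, and normalize. We obtain an abelian covering of germs $\X_x\to\X$, with group $G_x$. It is \'etale wherever all $D_i$ are Cartier. In particular, it is \'etale over the snc locus and over $\X-X_0$. Set
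$$Z_x=\{z_0=\cdots=z_r=0\}\subset\X_x .$$

\begin{lem}\label{LemLocal}
(1) The germ $Z_x$ is normal, $G_x$ acts faithfully on it, and $Z_x\to Z$ is \'etale in codimension one.

(2) If $Z$ is smooth at $x$, then $(\X,X_0)$ is snc at $x$.

(3) Suppose that $\dim Z\geq3$, that $Z$ has at worst a quotient singularity at $x$, and that $Z_x$ has at worst an isolated singularity. Then $Z_x$ and $\X_x$ are smooth, and $z_0,\dots,z_r$ are part of a system of coordinates.
\end{lem}

\begin{proof}
(1) The pair $(\X_x,\{z_0\cdots z_r=0\})$ is dlt, because the covering is \'etale over the snc locus and does not decrease log discrepancies. The scheme $Z_x$ is a generically reduced complete intersection in a Cohen--Macaulay germ, so it is reduced. Its components are lc centres. Two of them would meet along an lc centre, but $Z_x$ is smooth at the generic point of such a centre. So, $Z_x$ is irreducible and normal.

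The action is faithful, since the covering is \'etale over the generic point of $Z$. By adjunction for Cartier divisors, the residue of $\Omega$ generates $\omega_{Z_x}$. It is the pull-back of the volume form of $Z$, which has no zeros or poles near $x$. Hence there is no ramification divisor.

(2) By (1) and the purity of the branch locus, $Z_x=Z$ and $G_x$ is trivial. The regular sequence $z_0,\dots,z_r$ cuts out a smooth germ, which proves the assertion.

(3) By (1), $Z_x$ is an isolated quotient singularity of dimension at least $3$. Such a germ is rigid by Schlessinger \cite{S}. The flat mapping $(z_0,\dots,z_r)$ is a deformation of it. Hence,
$$\widehat{\OO}_{\X_x}\simeq\widehat{\OO}_{Z_x}[[z_0,\dots,z_r]].$$
If $Z_x$ were singular, $\X_x$ would have singular points with $z_0\cdots z_r\neq0$. This is impossible, since $\X_x$ is \'etale over the manifold $\X-X_0$.
\end{proof}

By (2), the pair $(\X,X_0)$ is snc along the one-dimensional strata. This recovers the result of \cite{NXY} mentioned above.

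\subsection{Charges}

Let $(S,\partial S)$ be a two-dimensional stratum. It is smooth near $\partial S$ and has rational double points elsewhere. On its minimal resolution $S'$, the divisor $\partial S$ is anticanonical and consists of cycles of rational curves. So, $S'$ is birationally ruled. A cycle cannot lie in a fibre of a ruling, hence $S'$ is rational. Then $H^1(\omega_{S'})=0$ shows that $\partial S$ is a single cycle.

The charge of $S$ is
$$Q(S)=12-\sum_{C\subset\partial S}(3+C^2),$$
where $C$ runs over the components of $\partial S$. It is well known that $Q(S)\geq0$, with equality if and only if $(S',\partial S)$ is toric (\cite{FM}, see also \cite{E} Section 2). In that case, $S'-\partial S$ contains no complete curve, so $S=S'$.

\begin{thm}\label{ThmIneq}
The expansion in Theorem \ref{ThmMain} (1) holds with
$$Q=12s_2-(3n-2)s_1=\sum_{\dim S=2}Q(S).$$
So, $Q\geq0$, and $Q=0$ if and only if all two-dimensional strata are smooth toric pairs.
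\end{thm}

\begin{proof}
We have
$$
j!\binom{m-1}{j}=m^j-\frac{j(j+1)}2m^{j-1}+\frac{(j-1)j(j+1)(3j+2)}{24}m^{j-2}-\cdots .
$$
By (\ref{s01}) and (\ref{tau}), the coefficient of $m^{n-1}$ in $\tau$ vanishes. The coefficient of $m^{n-2}$, multiplied by $(n-2)!$, is
$$
\frac{(n+1)(3n+2)}{24}s_0-\frac n2s_1+s_2=s_2-\frac{3n-2}{12}s_1 .
$$

A one-dimensional stratum $C$ lies on $n$ components $D_1,\dots,D_n$ and on $n$ two-dimensional strata. Its self-intersection numbers in these surfaces are the numbers $D_i\cdot C$. The other components meet $C$ transversally in two points in total. Since $X_0\cdot C=0$, we get $\sum_iD_i\cdot C=-2$. So, $C$ contributes $-(3n-2)$ to $\sum_SQ(S)$.
\end{proof}

\section{Tame points and toric quotients}

Even if $Q=0$, we cannot assume that $\X$ is smooth. We now describe the singularities which have to be allowed. The age of a matrix with eigenvalues $e^{2\pi\sqrt{-1}a_j}$ $(0\leq a_j<1)$ is $\sum a_j$.

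\begin{df}\label{DfTame}
Let $(Y,\partial Y)$ be a Calabi--Yau pair.
\begin{itemize}
\item[(i)] A point is tame if the analytic germ of the pair there is
$$(\C^a_z\times\C^b_w,\ \{z_1\cdots z_a=0\})/G,$$
where $G$ is a finite diagonal group and the age of each $g\neq1$ on $\C^b$ is an integer $\geq2$.
\item[(ii)] The pair is a toric quotient if there is a finite Galois covering $\tilde Y\to Y$, \'etale in codimension one, such that $\tilde Y$ is a smooth projective toric variety and the preimage of $\partial Y$ is its toric boundary.
\item[(iii)] The pair has toric boundary if $\partial Y\neq0$, all points of $\partial Y$ are tame, and each component $(E,\partial E)$ of $\partial Y$ is a toric quotient.
\end{itemize}
\end{df}

Tameness is an open condition, and it passes to strata. In (i), adding the ages of $g$ and $g^{-1}$ shows that the fixed space of $g$ in $\C^b$ has codimension at least $4$. So, a tame point on a stratum of dimension at most $3$ is an snc point. Also, $\C^b/G$ is Gorenstein and terminal by the Reid--Tai criterion.

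The charts in (i) make the tame locus and its strata into orbifolds. If the pair in (ii) is tame everywhere, then $\tilde Y\to Y$ is an \'etale covering of orbifolds, by purity.

\begin{lem}\label{LemOrbit}
Let $W$ be an orbit closure in a smooth projective toric variety. Every closed subvariety $\Gamma\subset W$ of codimension $c$ in $W$ meets an orbit of dimension at most $c$.
\end{lem}

\begin{proof}
We may take $W$ to be the smallest orbit closure containing $\Gamma$. If $\dim\Gamma=0$, there is nothing to prove. Otherwise, $\Gamma$ does not lie in the open orbit of $W$, which is affine. So, it meets an invariant prime divisor $W'\subset W$, and $\Gamma\cap W'$ has codimension $c$ in $W'$. We conclude by induction on $\dim\Gamma$.
\end{proof}

\begin{lem}\label{LemCentre}
Let $(E,\partial E)$ be a toric quotient which is tame everywhere. Let $P$ be a prime divisor over $E$ of log discrepancy at most $1$. Then the centre of $P$ meets a stratum of dimension at most $1$.
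\end{lem}

\begin{proof}
Let $\Gamma$ be the centre and $W$ be the smallest stratum containing it. By Lemma \ref{LemOrbit} on $\tilde E$, it suffices to show that $\Gamma$ has codimension at most $1$ in $W$. Suppose not.

Take a tame chart at a general point of $\Gamma$. It projects to $\C^b/G$, which is the germ of $W$. Let $W'\to\C^b/G$ be a resolution on which the preimage of $\Gamma$ is an snc divisor. This divisor is exceptional, and $\C^b/G$ is terminal. So, $dw_1\wedge\cdots\wedge dw_b$ vanishes along it.

Realize $P$ on a manifold mapping to $W'$. Near the image of a general point of $P$, choose coordinates $y_1,\dots,y_b$ on $W'$ such that $y_1=0$ is a component of the above divisor containing the image of $P$. Up to a unit, the volume form of $E$ is
$$
h(y)\ \bigwedge_{i=1}^a d\log\big(z_i^{|G|}\big)\wedge\bigwedge_{j=1}^b d\log y_j ,
$$
where $h$ is holomorphic and divisible by $y_1^2$. A wedge product of logarithmic differentials has at most a simple pole along $P$. So, the volume form vanishes along $P$, and the log discrepancy is at least $2$. This is a contradiction.
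\end{proof}

\begin{lem}\label{LemBlow}
Let $(Z,\partial Z)$ be a projective Calabi--Yau pair with toric boundary. Let $P_1,\dots,P_l$ be divisors over $Z$ of log discrepancy $0$. Let $F$ be an effective divisor with no component in $\partial Z$. Then there is a crepant projective birational morphism $(Z_1,\partial Z_1)\to(Z,\partial Z)$, which is an isomorphism over $Z-\partial Z$, such that
\begin{itemize}
\item[(a)] $(Z_1,\partial Z_1)$ has toric boundary,
\item[(b)] each $P_i$ is a component of $\partial Z_1$,
\item[(c)] the strict transform of $F$ contains no stratum.
\end{itemize}
\end{lem}

\begin{proof}
We blow up strata in the orbifold charts. Such a blow-up is crepant. It preserves tameness, because the coordinates $w$ are unchanged and a stabilizer acts trivially on those monomial coordinates which do not vanish at the point. The strict transform of a component $E$ is covered by a toric blow-up of $\tilde E$. The exceptional divisor is covered by the projectivization of a sum of line bundles on a smooth toric variety. Hence (a) is preserved.

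The centre of $P_i$ is a stratum at each stage. Blowing up these centres repeatedly gives (b) (\cite{KM} Lemma 2.45).

At each point stratum, expand an equation of $F$ in the coordinates $z_i$, and take the ideal generated by the monomials which occur. Its generators are local equations of boundary divisors, so it extends to a global monomial ideal. By Goward \cite{Go}, a sequence of blow-ups of strata makes the product of these ideals invertible. His procedure is combinatorial and applies to our charts. At each new point stratum, one of the monomials divides all the others. So, the equation of $F$ is a monomial times a unit there. Thus the strict transform contains no point stratum, which gives (c).
\end{proof}

\begin{lem}\label{LemFlat}
Suppose that $(Y,\partial Y)$ has toric boundary. Let $\mathcal{E}$ be the orbibundle $\Omega^1_Y(\log\partial Y)$, defined near $\partial Y$.

(1) For each component $E$ of $\partial Y$, the pull-back of $\mathcal{E}$ to $\tilde E$ is trivial.

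(2) There is an orbifold local system $\Lambda$ on a neighbourhood of $\partial Y$ such that $\Lambda\otimes\OO_{\partial Y}=\mathcal{E}|_{\partial Y}$. The group of each tame chart acts faithfully on its stalk.
\end{lem}

\begin{proof}
(1) The pull-back is an extension of $\OO$ by the trivial bundle $\Omega^1_{\tilde E}(\log\partial\tilde E)$, and $H^1(\tilde E,\OO)=0$.

(2) A smooth projective toric variety has no holomorphic $1$-forms. So, a trivial bundle on it has a unique holomorphic connection, and this connection is flat. By uniqueness, the connection on $\tilde E$ descends to the orbifold $E$. For the same reason, the connections on two components agree on their intersection. Therefore, the sections which are flat on every branch form a local system on $\partial Y$. Since $\partial Y$ is compact, it extends to a neighbourhood. The last assertion holds because $G$ acts faithfully on the span of the $dw_j$.
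\end{proof}

\section{Calabi--Yau pairs with toric boundary}

The goal of this section is the following theorem.

\begin{thm}\label{ThmKey}
A projective Calabi--Yau pair $(Z,\partial Z)$ of dimension $k\geq3$ with toric boundary is a toric quotient.
\end{thm}

This fails for $k=2$, where every anticanonical cycle is a toric boundary. Moreover, it cannot be proved in a neighbourhood of $\partial Z$ alone. Indeed, the resolutions of the cusps of Tsuchihashi \cite{T} have toric exceptional components, but their local system $\Lambda$ has infinite monodromy. We shall use the following global results.

\begin{thm}\label{ThmKX} (Koll\'ar--Xu \cite{KX} Theorem 49)
Let $(Z,\partial Z)$ be a $\Q$-factorial projective Calabi--Yau pair with a point stratum. Then there is a crepant birational mapping $\phi$ to a projective lc pair $(\bar Z,\partial\bar Z)$ with reduced boundary such that $\partial\bar Z$ is the support of an effective ample divisor $\bar A$, and $\phi^{-1}$ is an open embedding on $\bar Z-\partial\bar Z$.
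\end{thm}

Here, all lc centres lie in $\partial\bar Z$. So, $(\bar Z,\partial\bar Z-\epsilon\bar A)$ is a klt log Fano pair for small $\epsilon>0$. By Braun \cite{Br}, the smooth locus of such a variety has finite fundamental group.

\begin{thm}\label{ThmBMSZ} (Brown--McKernan--Svaldi--Zong \cite{BMSZ} Theorem 1.2)
Let $(Z,\partial Z)$ be a projective lc pair of dimension $k$ with reduced boundary and $K_Z+\partial Z\sim0$. If the components of $\partial Z$ satisfy $k$ independent linear relations modulo algebraic equivalence, then the pair is toric.
\end{thm}

\subsection{The complement of the boundary}

\begin{lem}\label{LemRay}
Let $Y$ be a $\Q$-factorial projective klt variety of dimension $k\geq3$ with $K_Y+\partial Y\sim0$. Suppose that, near $\partial Y$, the pair is isomorphic to a Calabi--Yau pair with toric boundary. Let $f:Y\to Y'$ be the birational contraction of an extremal ray $R$ which is negative for some klt pair $(Y,\Theta)$. If $f$ contracts no curve in $\partial Y$, then the exceptional locus of $f$ is disjoint from $\partial Y$.
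\end{lem}

\begin{proof}
Suppose the contrary. Then $E\cdot R>0$ for a component $E$ of $\partial Y$. A fibre of dimension at least $2$ would meet $E$ in a curve. So, all fibres have dimension at most $1$.

We claim that there is a prime divisor $P$ over $E$, of log discrepancy at most $1$ for $(E,\partial E)$, whose centre lies in ${\rm Exc}(f)$.

If $f$ is divisorial, we take a component of $E\cap{\rm Exc}(f)$. Suppose that $f$ is small. Let $Y^+$ be the flip and $E^+$ be the normalization of the strict transform of $E$. Since $E\to f(E)$ is finite and birational, we have a birational morphism $g:E^+\to E$. The strict transform of $E$ is negative on the flipped curves, so it contains them. Thus $g$ is not an isomorphism. As $E$ is $\Q$-factorial, $g$ has an exceptional divisor $P$, and $g(P)\subset{\rm Exc}(f)$. The divisor of the volume form of $E$ on $E^+$ is minus the different of $(Y^+,\partial Y^+)$, and the different is effective. So, the log discrepancy of $P$ is at most $1$. The claim is proved.

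By Lemma \ref{LemCentre}, some contracted curve $\ell$ passes through a point of a stratum of dimension at most $1$. The pair is snc at this point, and at least $k-1$ components of $\partial Y$ pass through it. Since $\ell\not\subset\partial Y$, we have
\begin{align}\label{Kl}
K_Y\cdot\ell=-\partial Y\cdot\ell\leq-(k-1)\leq-2 .
\end{align}

On the other hand, we can argue as in Mori \cite{Mo}. We have $R^1f_*\OO_Y=0$ by the Kawamata--Viehweg theorem and $R^1f_*\omega_Y=0$ by the Grauert--Riemenschneider theorem. The fibres have dimension at most $1$, so the vanishing passes to quotient sheaves. Hence $\ell\simeq\mathbb{P}^1$, and the line bundle $\mathcal{L}=(\omega_Y\otimes\OO_\ell)/{\rm torsion}$ has degree at least $-1$. If $NK_Y$ is Cartier, the natural mapping $\mathcal{L}^{\otimes N}\to\OO_Y(NK_Y)|_\ell$ is non-zero. So, $K_Y\cdot\ell\geq-1$. This contradicts (\ref{Kl}).
\end{proof}

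\begin{prop}\label{PropAffine}
Let $(Z,\partial Z)$ be as in Theorem \ref{ThmKey}. Then $Z$ is $\Q$-factorial, and the mapping $\phi$ of Theorem \ref{ThmKX} identifies $Z-\partial Z$ with the affine variety $\bar Z-\partial\bar Z$.
\end{prop}

\begin{proof}
A small $\Q$-factorialization of $Z$ is an isomorphism near $\partial Z$, where $Z$ has quotient singularities. If its open part is affine, it contracts no curve. So, we may assume that $Z$ is $\Q$-factorial.

Regard $\bar U=\bar Z-\partial\bar Z$ as an open subset of $Z-\partial Z$, and suppose that it is a proper subset. Since $\bar U$ is affine, its complement has pure codimension one. Apply Lemma \ref{LemBlow} to the components of $\partial\bar Z$ and to the closure of $(Z-\partial Z)-\bar U$. We obtain $Z_1$ with
$$Z_1-\bar U=\partial Z_1\cup F,$$
where $F\neq0$ is a reduced divisor containing no stratum. It has the following three properties.

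First, $F$ meets $\partial Z_1$. Indeed, the complement of an affine open set in a normal projective variety of dimension at least $2$ is connected.

Second, $F\cdot C\geq0$ for every curve $C\subset\partial Z_1$. This holds for the one-dimensional strata, since they do not lie in $F$. On a toric quotient, these generate the cone of curves.

Third, for an ample $\Q$-divisor $H$ and small rational $\delta>0$, every component of $F$ lies in the stable base locus of $F+\delta H$. To see this, note that the inverse of $\phi_1:Z_1\dashrightarrow\bar Z$ contracts no divisor. The components of $F$ have log discrepancy $1$ and do not meet $\bar U$, so $\phi_1$ contracts them. Let $M=\phi_1^*\bar A$. For sufficiently divisible $N$, the sections of both $N(F+\delta M)$ and $N\delta M$ are identified with those of $N\delta\bar A$. So, $NF$ is a fixed part of $|N(F+\delta M)|$. Since $M$ is big, after rescaling $H$ we have $M\sim_\Q H+M'$ with $M'\geq0$. Then every member of $|N(F+\delta H)|$ is at least $N(F-\delta M')$. This proves the third property.

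For small $\epsilon>0$, the pair $(Z_1,\partial Z_1+\epsilon F)$ is dlt. So, there is a big boundary $\Theta$ such that $(Z_1,\Theta)$ is klt and
$$K_{Z_1}+\Theta\sim_\Q\epsilon(F+\delta H).$$
By \cite{BCHM}, the minimal model program for this pair with scaling of $H$ terminates, and it contracts the divisors in the stable base locus. Hence it contracts every component of $F$.

Each ray $R$ in this program satisfies $(F+\delta H)\cdot R<0$ and $(F+\lambda H)\cdot R=0$ for some $\lambda>\delta$. Thus $F\cdot R<0$. By the second property, the first step contracts no curve in the boundary. By Lemma \ref{LemRay}, it is an isomorphism near the boundary. So, the second property and the hypotheses of Lemma \ref{LemRay} persist, and the same argument applies to every step. Therefore, a component of $F$ which meets $\partial Z_1$ is never contracted. This contradicts the first property.
\end{proof}

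\subsection{Construction of the toric covering}

\begin{proof}[Proof of Theorem \ref{ThmKey}]
By Proposition \ref{PropAffine}, we can embed $Z^\circ=Z-\partial Z$ as a closed subvariety of some $\C^N$. Apply the Lefschetz theorem of Goresky--MacPherson (\cite{GM} Part II, Section 1.2) to the smooth locus $Z^\circ_{\rm sm}$ and the hyperplane at infinity. Since $k\geq3$, it gives
$$\pi_1\big(Z^\circ_{\rm sm}\cap\{\|x\|>\rho\}\big)\simeq\pi_1(Z^\circ_{\rm sm})\qquad(\rho\gg0).$$
Hence the local system $\Lambda$ of Lemma \ref{LemFlat} extends from a neighbourhood of $\partial Z$ over $Z^\circ_{\rm sm}$.

Its monodromy is finite. Indeed, by Lemma \ref{LemBlow}, each component of $\partial\bar Z$ appears on an orbifold blow-up of $Z$, and the orbifold structure is trivial at its generic point. So, $\Lambda$ has trivial monodromy around it. Thus $\Lambda$ extends to $\bar Z_{\rm sm}$, whose fundamental group is finite.

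Let $\tilde Z\to Z$ be the normal Galois covering defined by the kernel of the monodromy. It is \'etale in codimension one. So, $(\tilde Z,\partial\tilde Z)$ is lc and $K_{\tilde Z}+\partial\tilde Z\sim0$. The groups of the tame charts act faithfully on $\Lambda$, so $\tilde Z$ is locally given by these charts near $\partial\tilde Z$. In particular, it is snc there. Each boundary component is covered by one of the toric varieties $\tilde E$, so its curve classes are spanned by one-dimensional strata.

Now, $\mathcal{E}=\Omega^1_{\tilde Z}(\log\partial\tilde Z)$ is trivial on $\partial\tilde Z$. For a section $\eta$ of $\mathcal{E}|_{\partial\tilde Z}$, the residue $r_E(\eta)$ along a component $E$ is a constant. Set
$$D_\eta=\sum_Er_E(\eta)E .$$
Evaluating at a point stratum, we see that these divisors span a space of dimension at least $k$. For a one-dimensional stratum $C$, consider the residue sequence
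$$0\to\Omega^1_C\to\mathcal{E}|_C\to\bigoplus_E\OO_{E\cap C}\to0 .$$
Its connecting homomorphism sends $(r_E)_E$ to $\sum r_E\,c_1(E)|_C\in H^1(\Omega^1_C)$, up to a non-zero constant. Hence $D_\eta\cdot C=0$. These are linear conditions with rational coefficients. Therefore, there are $k$ independent divisors with integral coefficients, supported on $\partial\tilde Z$, which are numerically trivial on $\partial\tilde Z$.

Let $D$ be one of them. Let $H$ be very ample, and $S\subset\tilde Z$ be a surface cut out by general members of $|H|$. The surface $S-\partial\tilde Z$ is affine. The polar divisor $A$ of a general linear combination of its affine coordinates is nef and big, and it is supported on $S\cap\partial\tilde Z$. We have $(D|_S)^2=D|_S\cdot A=0$, so $D|_S$ is numerically trivial by the Hodge index theorem. Thus,
$$D\cdot H^{k-1}=D^2\cdot H^{k-2}=0 .$$
By the Hodge index theorem on $\tilde Z$, the Cartier divisor $D$ is numerically trivial. So, a multiple of $D$ is algebraically trivial.

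By Theorem \ref{ThmBMSZ}, $(\tilde Z,\partial\tilde Z)$ is toric. It is smooth, since it is smooth along its boundary.
\end{proof}

\subsection{Log smooth pairs}

\begin{proof}[Proof of Theorem \ref{ThmToric}]
The strata of a toric pair are toric. For the converse, we use induction on $k=\dim Z$. The case $k=2$ is the hypothesis. Let $k\geq3$. Each component of $\partial Z$ contains a point stratum by (iii) of Section 1.1, so it is toric by induction. By Theorem \ref{ThmKey}, there is a toric covering $\tilde Z\to Z$ which is \'etale in codimension one. Since $Z$ is smooth, it is \'etale. Its degree divides $\chi(\OO_{\tilde Z})=1$.
\end{proof}

\begin{cor}
Let $(Z,\partial Z)$ be as in Theorem \ref{ThmToric}, of dimension $k$, with $s_j$ strata of dimension $j$. Then
$$\sum_C(-K_Z\cdot C)\leq12s_2-(3k-5)s_1,$$
where $C$ runs over the one-dimensional strata. Equality holds if and only if the pair is toric.
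\end{cor}

\begin{proof}
A curve $C$ lies on $k-1$ two-dimensional strata. Its self-intersection numbers in them add up to $\partial Z\cdot C-2$. So, the right side minus the left side is $\sum_SQ(S)$.
\end{proof}

For toric manifolds, this equality is a known identity (see Godinho--von Heymann--Sabatini \cite{GHS}). The corollary shows that it characterizes them.

\section{Degenerations with $Q=0$}

We return to a minimal model $\X$ of a maximal degeneration.

\begin{thm}\label{ThmEq}
Suppose that $Q=0$. Then every point of $X_0$ is tame, and every stratum of $X_0$ is a toric quotient. Moreover, $X_t$ is an \'etale quotient of an abelian variety.
\end{thm}

\begin{proof}
We show by induction on $k$ that each $k$-dimensional stratum $Z$ is a toric quotient and that $(\X,X_0)$ is tame along $Z$.

If $k\leq2$, then $Z$ is a smooth toric variety by Theorem \ref{ThmIneq}. By Lemma \ref{LemLocal} (2), the pair $(\X,X_0)$ is snc along $Z$.

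Let $k\geq3$. By induction, $(Z,\partial Z)$ has toric boundary. By Theorem \ref{ThmKey}, it has a toric covering $\tilde Z\to Z$. In particular, $Z^\circ=Z-\partial Z$ is affine and has quotient singularities.

Let $\Sigma$ be the set of points $x\in Z^\circ$ for which the germ $Z_x$ of Section 1.2 is singular. For $y\in Z^\circ$ near $x$, the germ $Z_y$ is a germ of $Z_x$ at a point over $y$. So, $\Sigma$ is a closed analytic subset of $Z^\circ$.

A tame point of $(\X,X_0)$ does not lie in $\Sigma$. Indeed, the group $G$ of its chart acts faithfully on the coordinates $z$, since otherwise $\X-X_0$ would be singular. So, $\X_x$ is the chart itself, and $Z_x=\C^b$. Since tameness is open, $\Sigma$ is disjoint from a neighbourhood of $\partial Z$. Thus it is a compact analytic subset of an affine variety, hence finite. By Lemma \ref{LemLocal} (3), it is empty.

So, each $x\in Z^\circ$ has a chart as in Definition \ref{DfTame} (i) with the diagonal group $G_x$, except that the condition on ages remains to be checked. By Lemma \ref{LemLocal} (1), the action of $G_x$ on $Z_x$ is that of the stabilizer of a point over $x$ in the open torus of $\tilde Z$. An automorphism of a torus is the composite of a translation and a group automorphism. So, $g\neq1$ acts on the tangent space by an integral matrix. It has determinant $1$, because $g$ preserves the volume form. Hence the codimension $c$ of its fixed space is positive and even, and its age is $c/2$.

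Suppose that $c=2$. By Lemma \ref{LemOrbit}, $g$ fixes a point of $\tilde Z$ over a stratum of dimension at most $2$. But $Z$ is smooth along these strata, so $\tilde Z\to Z$ is \'etale there and the stabilizers are trivial. Hence $c\geq4$, and $x$ is tame. This completes the induction.

Now, $\X$ is an orbifold, and $(\X,X_0)$ has toric boundary. The orbibundle $\mathcal{E}=\Omega^1_\X(\log X_0)$ has Chern classes in $H^*(\X,\Q)$. Its restriction to $X_t$ is an extension of $\Omega^1_{X_t}$ by $\OO$. Let $L$ be a relatively ample line bundle. The cycle $X_t$ is homologous to $X_0=\sum D_i$. By Lemma \ref{LemFlat} (1),
$$
c_2(X_t)\cdot L^{n-2}=\sum_ic_2(\mathcal{E})\cdot L^{n-2}\cdot[D_i]=0 .
$$
Since $c_1(X_t)=0$, the Ricci-flat K\"ahler metric of Yau \cite{Y} in the class $L$ is flat. By Bieberbach's theorem, $X_t$ has a finite \'etale covering by a complex torus, which is projective.
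\end{proof}

Theorems \ref{ThmIneq} and \ref{ThmEq} prove Theorem \ref{ThmMain}. In terms of strata, we obtain the following statement.

\begin{cor}
Let $\X$ be a minimal model of a maximal degeneration. Unless $X_t$ is an \'etale quotient of an abelian variety, $X_0$ has a two-dimensional stratum which is not a toric pair, and $12s_2>(3n-2)s_1$.
\end{cor}

\section{Inverse period mappings and domains of type $IV$}

Finally, let us see how the positivity of $Q$ restricts the domains which parametrize Calabi--Yau manifolds.

Let $\mathcal{D}=J+\sqrt{-1}\,C$ be an irreducible symmetric tube domain of rank $r$. Here, $C$ is the positive cone of a simple Euclidean Jordan algebra $J$, whose norm has degree $r$. If $r=1$, then $\mathcal{D}$ is the upper half plane. If $r=2$, it is a domain of type $IV$.

Let $\Gamma$ be a neat arithmetic group for which this presentation comes from a zero-dimensional cusp. Let $\Gamma_C\subset{\rm Aut}(C)$ be the image of the stabilizer of the cusp. Consider a smooth projective family of $n$-dimensional manifolds with trivial canonical bundle over a dense Zariski open subset of $\mathcal{D}/\Gamma$. An algebraic curve germ in this subset which tends to the cusp has a monodromy vector $v\in C$, defined up to $\Gamma_C$. By the construction of toroidal compactifications, every rational ray of $C$ occurs in this way.

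\begin{df}
We say that the family is polynomial at the cusp if there is a polynomial $p$ on $J$ with the following property. Whenever the family over such a germ has a minimal model, the degeneration is maximal, and the central fibre has $p(v)$ components for every choice of $v$.
\end{df}

As we saw in the introduction, this holds with $p(v)=\frac12(v,v)+2$ for lattice polarized $K3$ surfaces, and with $p(v)=\det v$ for principally polarized abelian varieties.

\begin{cor}
Suppose that the family is polynomial at the cusp and that its members are not \'etale quotients of abelian varieties. Then $\mathcal{D}$ is the upper half plane or a domain of type $IV$.
\end{cor}

\begin{proof}
On each rational ray of $C$, take a germ with a minimal model and with monodromy vector $v$. Its base change of order $m$ has a minimal model for infinitely many $m$. By Proposition \ref{PropTau}, we have $p(m\gamma v)=\tau(m)$ as polynomials in $m$, for all $\gamma\in\Gamma_C$. So, the homogeneous parts $p_j$ of $p$ are $\Gamma_C$-invariant. By Theorem \ref{ThmMain}, both $p_n$ and $p_{n-2}$ are non-zero.

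Suppose that $r\geq3$. Then $\Gamma_C$ is a lattice in the non-compact simple group of those automorphisms of $C$ which preserve the norm. By the Borel density theorem, $p_j$ is invariant under the identity component of this group, which is transitive on the elements of $C$ of norm $1$. So, $p_j$ is a multiple of a power of the norm. Thus $r$ divides both $n$ and $n-2$, which is impossible.
\end{proof}

We close with two problems which we leave open.
\begin{itemize}
\item Is a family polynomial at the cusp whenever it degenerates maximally there and is smooth over all of $\mathcal{D}/\Gamma$? By the above corollary, a positive answer would exclude such families of simply connected manifolds over all irreducible tube domains of rank at least $3$.
\item For $K3$ surfaces, $Q$ is always $24$. What is the smallest value of $Q$ for simply connected manifolds of a given dimension?
\end{itemize}

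\end{document}
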